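\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aQ}{\overline{\mathbb{Q}}}
\newcommand{\aQp}{\overline{\mathbb{Q}}_p}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cm}{\mathrm{cm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[The Neukirch--Uchida theorem in level 1]
{On number fields determined by their Galois groups unramified outside $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

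\begin{abstract}
We prove cases of the Neukirch--Uchida theorem in which only one prime is allowed to ramify. If a number field $K$ contains a CM field of degree at least $6$, and $p$ is an odd prime that splits completely in $K$, then the Galois group of the maximal extension of $K$ unramified outside $p$ determines $K$ among all number fields. For each odd $p$, every number field has a finite extension that is determined in this way. The proof uses Poitou--Tate duality, Hecke characters of towers of CM fields, and the theorem of Waldschmidt and Masser on matrices of $p$-adic logarithms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. For a number field $K\subset\aQ$, let $\tK$ be the maximal extension of $K$ that is unramified at all finite places not above $p$. Put $\Pi_K=\Gal(\tK/K)$. This is the fundamental group of $\operatorname{Spec}O_K[1/p]$, and its representations are the Galois representations of level 1. Homomorphisms of topological groups are always continuous.

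We say that $K$ is \emph{determined by} $\Pi_K$ if every number field $K'$ with $\Pi_{K'}\simeq\Pi_K$ is isomorphic to $K$.

\subsection{The main result}

\begin{theorem}\label{main}
Suppose that $K$ contains a CM field of degree at least $6$, and that $p$ splits completely in $K$. Then $K$ is determined by $\Pi_K$.
\end{theorem}

Khare \cite{Kh} showed that the odd irreducible 2-dimensional mod $p$ representations of $\Pi_\Q$ come from cusp forms on $SL_2(\Z)$. All levels were then treated by Khare and Wintenberger \cite{KW}. A reciprocity law of this kind uses data supplied by the field: inertia at $p$ gives the weight, and Frobenius elements give the Hecke eigenvalues. Our question is whether these data, and the field itself, are already contained in the group $\Pi_K$. Grothendieck's anabelian philosophy suggests that they are. For affine curves over finite fields the analogous statement is due to Tamagawa \cite{Ta}.

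We recall what is known for number fields. Neukirch \cite{Ne} and Uchida \cite{Uc} proved that the absolute Galois group determines the field. Much smaller quotients are now known to suffice (\cite{ST}, \cite{KS}, \cite{Sh2}), and open homomorphisms are treated in \cite{OAI}. Shimizu \cite{Sh1} restricts the ramification to a set of primes of positive upper density, under some further hypotheses. All these results allow infinitely many primes to ramify. For a finite set containing the places above two rational primes, Ivanov \cite{Iv1} showed that recovering the decomposition groups at the ramified places is equivalent to recovering the cyclotomic character. He recovered both under a finiteness hypothesis, and \cite{Iv2} contains further conditional results. We know of no earlier theorem that identifies the field unconditionally, for an infinite class of fields, when a single prime may ramify.

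We prove more than Theorem \ref{main}. Let $c$ denote complex conjugation. Call $K$ \emph{admissible} if it contains a CM field $F$ such that all places above $p$ split completely in $K/F$, and one of the following holds:
\begin{itemize}
\item[(a)] $p$ splits completely in $F$, and $[F:\Q]\ge 6$;
\item[(b)] $F$ is Galois over $\Q$ and contains $\mu_p$, a decomposition group $D$ at $p$ does not contain $c$, and $D\times\langle c\rangle$ has at least $2|D|+10$ free orbits on the places of $F$ above $p$.
\end{itemize}
Let $\Omega_K\subset\tK$ be the largest Galois extension of $K(\mu_p)$ whose decomposition groups above $p$ are pro-$p$. It is Galois over $K$, and contains the maximal pro-$p$ extension of $K(\mu_p)$ unramified outside $p$.

\begin{theorem}\label{isom}
Let $K$ be admissible, let $K'$ be any number field, and let $\sigma:\Pi_K\to\Pi_{K'}$ be an isomorphism. There is a unique isomorphism of fields $g:\Omega_K\to\Omega_{K'}$ such that $\sigma(\gamma)g=g\gamma$ on $\Omega_K$ for all $\gamma\in\Pi_K$. In particular $g(K)=K'$.
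\end{theorem}

Thus $\Pi_K$ determines the Frobenius classes in $\Gal(\Omega_K/K)$ at all the unramified places. The following corollaries are proved in Section \ref{cors}.

\begin{cor}\label{cofinal}
For every odd prime $p$, every number field has a finite extension $K$ that is determined by $\Pi_K$.
\end{cor}

\begin{cor}\label{quadratic}
Order the quadratic fields in which $p$ splits by the absolute value of the discriminant. Those that are determined by $\Pi_K$ have density one.
\end{cor}

\begin{cor}\label{finite}
An admissible field $K$ is determined by the list of finite groups that occur as Galois groups of extensions of $K$ unramified outside $p$ and $\infty$.
\end{cor}

These results fall short of the full anabelian statement in two ways. They do not cover all $K$ (in particular not $K=\Q$), and they identify $\sigma$ only on $\Omega_K$. We return to this in Section \ref{remarks}.

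\subsection{Sketch of proof}

The classical proof matches the decomposition groups of the two fields at almost all primes, and then applies the Chebotarev theorem. Here only the places above $p$ are available. We make up for this by passing to fields with very many such places, and by using transcendence theory in place of the Chebotarev theorem. The steps are as follows.

\begin{itemize}
\item We recover the decomposition groups above $p$ from the dualizing module of $\Pi_K$ (Proposition \ref{local}). This works for every $K$. The model is the fact that the fundamental group of an acylindrical 3-manifold determines its boundary subgroups, see \cite{Sw}.

\item Starting from $F$, we build towers of CM fields in which one completion is large and stays fixed, while the number of places above $p$ grows (Proposition \ref{tower}). It follows that $\sigma$ respects Frobenius at $p$.

\item These fields have algebraic Hecke characters that are ramified at boundedly many places and have algebraic values at all the others. This forces their transports by $\sigma$ to be algebraic. Hence $\sigma$ respects the rational structure on Hodge--Tate weights (Proposition \ref{rational}). The idea goes back to the proof by Serre, Waldschmidt and Henniart that rational abelian representations are locally algebraic (\cite{Se}, \cite{Wa1}, \cite{He}). The relevance of Hodge--Tate weights to anabelian questions was shown by Mochizuki \cite{Mo}.

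\item Now the logarithms of the units of a field $L$, and those of the corresponding field $L'$, span the same space. This space is too small to hold two unrelated unit groups together with the elements that come from $p$-units. So the two groups overlap (Proposition \ref{overlap}).

\item We apply this to the layers of $\Z_p$-extensions and obtain $g$. These layers play the role of the auxiliary abelian extensions in \cite{Uc}.
\end{itemize}

\section{Matrices of logarithms}

\subsection{Notation}

Fix embeddings of $\aQ$ in $\C$ and in $\aQp$. Normalise the valuation and the logarithm on $\aQp^\times$ by $\ord p=1$ and $\log p=0$. Put $\cL=\log(\aQ^\times)$. The kernel of $\log$ on $\aQ^\times\otimes\Q$ is $p^\Q$. We write $G_L$ for the absolute Galois group of $L$, $\chi$ for the $p$-adic cyclotomic character, and $\Q^{\cm}$ for the union of all CM fields.

For $L\subset\aQ$ let $\Sigma_L$ be the set of embeddings $L\to\aQ$, and $P_L$ the set of places above $p$. An embedding $\tau$ induces a place $[\tau]$. For a finite sum $\lambda=\sum\lambda_\tau\tau\in\Q[\Sigma_L]$ and $u\in L^\times\otimes\Q$, put
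$$[\lambda]=\sum\lambda_\tau[\tau],\qquad \lambda(u)=\prod\tau(u)^{\lambda_\tau}\in\aQ^\times\otimes\Q .$$
The expression $\log\lambda(u)=\sum\lambda_\tau\log\tau(u)$ also makes sense for $\lambda\in\aQp[\Sigma_L]$.

Let $L$ be a number field and $y\in P_L$. We write $\widehat{L}_y^\times$ for the pro-$p$ completion of $L_y^\times$, and $\lambda_y$ for the part of $\lambda$ supported on the embeddings that induce $y$. The space $\Hom(L_y^\times,\aQp)$ has as a basis the functions $\log\tau$ with $[\tau]=y$, together with $\deg_y=\ord\circ N_{L_y/\Q_p}$. We normalise local class field theory so that $\deg_y$ corresponds to the map $\deg:G_{L_y}\to\Z_p$ that records the action on the residue field as a power of the absolute Frobenius.

A character $\psi\in\Hom(\Pi_L,\aQp)$ has local components $\psi_y=\log\lambda_y+e_y\deg_y$. We call $\lambda\in\aQp[\Sigma_L]$ its \emph{weight}. By class field theory, $\psi\mapsto\lambda$ is a bijection onto the set of $\lambda$ such that $\log\lambda$ kills $O_L^\times$, and
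\begin{equation}\label{rec}
\log\lambda(u)+\sum_{y\in P_L} e_y\deg_y(u)=0\qquad\text{for all } u\in O_L[1/p]^\times .
\end{equation}
Choose $\pi_y\in O_L[1/p]^\times\otimes\Q$ with $\deg_y\pi_y=1$ and $\deg_z\pi_y=0$ for $z\ne y$. Then $e_y=-\log\lambda(\pi_y)$. For rational $\lambda$ and $g\in G_\Q$ we have
\begin{equation}\label{val}
\ord\big((g\lambda)(\pi_y)\big)=\frac{\text{coefficient of $y$ in }[g\lambda]}{[L_y:\Q_p]} .
\end{equation}

\subsection{Lower bounds for ranks}

We use two results from transcendence theory.

\begin{theorem}\label{WM}
(i) (Waldschmidt--Masser; \cite{Wa1}, and \cite{Da} for this formulation.) Suppose a $d\times n$ matrix with entries in $\cL$ has rank less than $dn/(d+n)$. Then after rational changes of basis on both sides it has a $d'\times n'$ block of zeros with $d'/d+n'/n>1$.

(ii) (Waldschmidt, \cite{Wa2}.) The $p$-adic rank of the unit group of a number field is at least half its rank.
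\end{theorem}

Consider a bilinear pairing $\Lambda\times Y\to\cL$ of $\Q$-vector spaces, with $d=\dim\Lambda$ finite. For a subspace $\Lambda_1\subset\Lambda$, let $\nu(\Lambda_1)$ be the codimension of $\Lambda_1^\perp$ in $Y$. Let $\rk(\Lambda_1)$ be the rank over $\aQp$ of the matrix of the pairing on $\Lambda_1\times Y$. The next lemma is a standard way of using part (i), compare \cite{Roy}.

\begin{lemma}\label{slope}
(i) Let $\dim Y$ be finite and $\mu>0$. If $\nu(\Lambda_1)\ge\mu\dim\Lambda_1$ for all $\Lambda_1$, then $\rk(\Lambda)\ge d\mu/(1+\mu)$. The inequality is strict if $\nu(\Lambda)>\mu d$.

(ii) Let $Y$ be arbitrary. If $\nu(\Q\lambda)\ge d^2$ for all $\lambda\neq0$, then $\rk(\Lambda)=d$.
\end{lemma}

\begin{proof}
(i) Choose $\Lambda_1\ne0$, of dimension $d_1$, for which $\mu_1=\nu(\Lambda_1)/d_1$ is minimal. By minimality the matrix of $\Lambda_1\times Y/\Lambda_1^\perp$ has no zero block as in Theorem \ref{WM}. So $\rk(\Lambda_1)\ge d_1\mu_1/(1+\mu_1)$. For the pairing on $\Lambda/\Lambda_1\times\Lambda_1^\perp$ we have $\nu(\Lambda_2/\Lambda_1)=\nu(\Lambda_2)-\nu(\Lambda_1)$, so it satisfies the hypothesis with $\mu_1\ge\mu$. The rank of $\Lambda$ is at least the sum of the two ranks. Both assertions follow by induction on $d$.

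(ii) For a finite-dimensional $Y_0\subset Y$, the set of $\lambda$ whose values on $Y_0$ span a $\Q$-space of dimension less than $d^2$ is Zariski closed in $\Lambda$. These sets decrease as $Y_0$ grows, so one of them is $\{0\}$. Apply (i) to this $Y_0$ with $\mu=d$. We get $\rk(\Lambda)\ge d^2/(d+1)>d-1$.
\end{proof}

\begin{lemma}\label{dirichlet}
Let $L$ be a number field, $\lambda\in\Q[\Sigma_L]$, and $V$ the span of $G_\Q\lambda$. Then $\lambda(O_L^\times)$ has rank at least $\dim(1+c)V-1$. Moreover $\lambda$ kills $O_L^\times$ if and only if $(1+c)V$ consists of multiples of $\sum_\tau\tau$.
\end{lemma}

\begin{proof}
If $\lambda(u)=1$ then $v(u)=1$ for all $v\in V$. So the rank of $\lambda(O_L^\times)$ is at least the real rank of the pairing $(v,u)\mapsto\ln|v(u)|$ on $V\times O_L^\times$. By Dirichlet's theorem, the only $c$-invariant real vectors orthogonal to all units are the multiples of $\sum\tau$. This gives the inequality and one implication. The other follows from Kronecker's theorem.
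\end{proof}

\section{Decomposition groups}

In this section $K$ and $K'$ are arbitrary. Let $X=P_{\tK}$. For $x\in X$ let $D_x\subset\Pi_K$ be the decomposition group, and $\tK_x$ the union of the completions at $x$ of the number fields in $\tK$.

\subsection{Density of $p$-units}

Let $H_j\subset\tK$ be the Hilbert class field of $\Q(\mu_{p^j})$, and $C_j$ the class group. The prime above $p$ is principal, so it splits completely in $H_j$. The ambiguous class number formula bounds the order of the $c$-invariants of $C_j$ by $2^{p^j}h_j^+$. Hence $|C_j^{1-c}|\ge 2^{-p^j}h_j^-$. As $\ln h_j^-\sim\frac14\varphi(p^j)\ln p^j$ (\cite{Was}, Theorem 4.20), we see that $|C_j^{1-c}|$ grows faster than any power of $p^j$.

\begin{prop}\label{dense}
Let $L_0\subset\tK$ be a number field, and let $x_1,\dots,x_s\in X$ have distinct restrictions to $L_0$. For $j$ large and $L=L_0H_j$, the image of $O_L[1/p]^\times$ in $\prod_i\widehat{L}^\times_{x_i}$ has open closure.
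\end{prop}

\begin{proof}
Let $T\subset\Sigma_L$ be the set of embeddings that induce one of the $x_i$, and put $L_1=L_0(\mu_{p^j})$. The places above $p$ split completely in $L/L_1$. So $T$ injects into $\Sigma_{L_1}$, and $|T|\le[L_0:\Q]p^j$.

Let $N$ be the normal closure of $L_1$ over $\Q$, and $B=\Gal(NH_j/N)$. This is a $c$-stable subgroup of $C_j$ whose index is bounded independently of $j$. It acts freely on $\Sigma_L$ and preserves the fibres of $\Sigma_L\to\Sigma_{L_1}$. So for $0\ne\lambda\in\Q[T]$ the translates $b\lambda$ have disjoint supports, and every character of $B$ occurs in $V\otimes\C$, with $V$ as in Lemma \ref{dirichlet}. Each pair of distinct characters exchanged by $c$ contributes to $(1+c)V$. Therefore
$$\dim(1+c)V\ \ge\ \tfrac12\big(|B|-|B/B^{1-c}|\big)\ \ge\ \tfrac12\big(|B^{1-c}|-1\big).$$
For large $j$ this exceeds $|T|^2$. By Lemmas \ref{dirichlet} and \ref{slope}(ii), the logarithms of the units of $L$ span $\prod_iL_{x_i}$ over $\Q_p$. The elements $\pi_{x_i}$ supply the valuations.
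\end{proof}

Results like part (i) below go back to Kuz'min, see \cite{Wi}.

\begin{cor}\label{closed}
(i) The field $\tK_x$ has no cyclic extension of degree $p$. If $H\subset D_x$ is closed with fixed field $M$, and $A$ is a discrete $p$-primary $H$-module, then $H^i(H,A)=H^i(G_M,A)$ for all $i$.

(ii) If $x\ne y$, then $\chi$ is injective on each $p$-Sylow subgroup of $D_x\cap D_y$. Such a subgroup is thus trivial or isomorphic to $\Z_p$.
\end{cor}

\begin{proof}
(i) Let $a\in\tK_x^\times$, and take $L$ as in Proposition \ref{dense} with $a\in L_x$. For some $m$ we have $a^{p^m}=ub^{p^{m+1}}$, where $u$ is a $p$-unit of $L$ and $b\in L_x$. Now $\tK$ contains all $p$-power roots of $u$ and of $1$. So $a$ is a $p$th power in $\tK_x$. Thus $H^1(G_{\tK_x},\F_p)=0$. The higher groups vanish because $p^\infty$ divides $[\tK_x:\Q_p]$. The second assertion follows by Hochschild--Serre. In particular $D_x$ has finite $p$-cohomological dimension, and so has no element of order $p$.

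(ii) Suppose that $g\in D_x\cap D_y$ generates a copy of $\Z_p$, and that $\chi(g)=1$. By Kummer theory there is an $a\in\tK_x$ that is fixed by $g$, while $a^{1/p}$ is not. Take $L$ as in Proposition \ref{dense} for the pair $x,y$, with $a\in L_x$. Let $g_1=g^{p^m}$ lie in $\Pi_L$. Kummer pairing with $g_1$ gives homomorphisms $\kappa_x$ and $\kappa_y$ from $\widehat L_x^\times$ and $\widehat L_y^\times$ to $\Z_p(1)$, and $\kappa_x(a)\ne0$. They agree on the $p$-units of $L$. So $\kappa_x-\kappa_y$ vanishes on an open subgroup of $\widehat L_x^\times\times\widehat L_y^\times$, and hence everywhere. This is a contradiction.
\end{proof}

\subsection{The local correspondence}

Let $\sigma:\Pi_K\to\Pi_{K'}$ be an isomorphism. For $K\subset L\subset\tK$ we write $L'$ for the fixed field of $\sigma(\Gal(\tK/L))$. Objects attached to $K'$ carry a prime.

\begin{prop}\label{local}
There is a unique bijection $x\mapsto x'$ from $X$ to $X'$ with $\sigma(D_x)=D_{x'}$. For each finite $L/K$ in $\tK$ it induces a bijection $y\mapsto y'$ from $P_L$ to $P_{L'}$ that preserves local degrees. In particular $[L:\Q]=[L':\Q]$.
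\end{prop}

\begin{proof}
Write $C(Y,A)$ for the locally constant functions $Y\to A$. We use the following remark.

\smallskip
$(*)$ \emph{Let $Y$ be an inverse limit of finite $H$-sets, with surjective transition maps. A class in $H^i(H,C(Y,A))$ is zero if its image in $H^i(H_y,A)$ is zero for every $y\in Y$, where $H_y$ is the stabiliser.}
\smallskip

\noindent Indeed, the class comes from a finite quotient of $Y$. For each $y$ it dies on the stabiliser of the image of $y$ in some larger finite quotient. By compactness one quotient works for all $y$, and Shapiro's lemma applies.

Identify the two groups by $\sigma$, and consider the dualizing module
$$I=\varinjlim_n\varinjlim_U H^2(U,\Z/p^n)^\vee ,$$
where $U$ runs over the open subgroups and the maps are dual to corestriction. Passing to the limit in the first four terms of the Poitou--Tate sequence for $\mu_{p^n}$ (\cite{NSW}, 8.6.10) gives an exact sequence
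\begin{equation}\label{dual}
0\to\Q_p/\Z_p(\chi)\to C(X,\Q_p/\Z_p(\chi))\to I\to0 .
\end{equation}
There is a second such sequence, with $X'$ and $\chi'$ and the same $I$.

Fix $x'\in X'$, and put $H=D_{x'}$ and $A_2=\Q_p/\Z_p(\chi'^2\chi^{-1})$. By the second sequence, the $H$-module $I(\chi'\chi^{-1})$ is the direct summand of $C(X',A_2)$ consisting of the functions that vanish at $x'$. We claim that its $H^1$ is zero. By $(*)$ it is enough to show that $H^1(C,A_2)=0$ for a $p$-Sylow subgroup $C$ of $H\cap D_y$, where $y\in X'$ and $y\ne x'$.

By Corollary \ref{closed}(ii) we may assume that $C\simeq\Z_p$, with $\chi'$ injective on $C$. The map $f\mapsto f(y)-f(x')$ is a $C$-equivariant surjection $I\to\Q_p/\Z_p(\chi')$. By (\ref{dual}), $I$ is a union of divisible subgroups, on each of which some open subgroup acts through $\chi$. One of them maps onto $\Q_p/\Z_p(\chi')$. So $\chi=\chi'$ on an open subgroup of $C$. Hence $\chi'^2\chi^{-1}$ is non-trivial on $C$, and $H^1(C,A_2)=0$ because $A_2$ is divisible. This proves the claim.

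Put $A=\Q_p/\Z_p(\chi')$ and twist (\ref{dual}) by $\chi'\chi^{-1}$. The claim shows that $H^2(H,A)$ injects into $H^2(H,C(X,A))$. By Corollary \ref{closed}(i), $H^2(H,A)=\Q_p/\Z_p$. So by $(*)$ there is an $x\in X$ with $H^2(H\cap D_x,A)\neq0$. By Corollary \ref{closed}(i) again, $p^\infty$ does not divide $[H:H\cap D_x]$. Therefore $D_x$ contains an open subgroup of the wild inertia group of $H$.

No such open subgroup is procyclic, as one sees from the extension generated by $\mu_{p^\infty}$ and $p^{1/p^\infty}$. So by Corollary \ref{closed}(ii) only one $x$ has this property. As wild inertia is normal in $H$, we get $D_{x'}\subset D_x$. By symmetry $D_x\subset D_{x''}$ for some $x''\in X'$, and Corollary \ref{closed}(ii) gives $x''=x'$. This proves the existence and uniqueness of the bijection, which is then equivariant. Finally, $-[L_x:\Q_p]$ is the Euler characteristic of $D_x\cap\Pi_L$ with coefficients in $\F_p$.
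\end{proof}

\section{Towers of CM fields}

From now on $K$ is admissible, with CM subfield $F$. Note that $c$ moves every place of $F$ above $p$. In this section we fix $x\in X$.

For a CM field $E\supset F$ put $E^-=\{u\in O_E[1/p]^\times: u\,c(u)=1\}$. All conjugates of any root of such a $u$ have absolute value $1$. So adjoining $p$-power roots of elements of $E^-$ gives a CM field that is unramified over $E$ outside $p$. A $p^a$th root of an element of $E^-\otimes\Z_p$ means a root of a representative modulo $p^a$.

A \emph{stage} is a CM number field $E$, with $F(\mu_p)\subset E\subset\widetilde F$, such that the stabiliser $D\subset\Aut(E)$ of $w=x|_E$ has order $m=[E_w:\Q_p]$. Let $r(E)$ be the number of free orbits of $D\times\langle c\rangle$ on $P_E$. The stage is \emph{large} if $r(E)\ge2m+10$.

\begin{lemma}\label{start}
There is a large stage.
\end{lemma}

\begin{proof}
In case (b) take $E=F$. In case (a), $F^-\otimes\Z_p$ is free of rank at least $3$, and $\widehat F_x^\times\simeq\Z_p^2$. So there is a $u\in F^-$ that is not a $p$th power in $F$, but has a $p^4$th root $\alpha$ in $F_x=\Q_p$. The CM field $F_1=F(\alpha)$ has completion $\Q_p$ at $x$. It has five places above $x|_F$, since $T^{p^4}-1$ has five irreducible factors over $\Q_p$.

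Thus $F_1^-\otimes\Z_p$ is free of rank at least $5$. It contains elements $u_1,u_2,u_3$ that are independent modulo $p$ and trivial in $\widehat F_{1,x}^\times$. Let $E$ be obtained from $F_1$ by adjoining $\mu_{p^2}$ and the $p^2$th roots of the $u_i$. Then $\Gal(E/F_1)=(\Z/p^2)^3\rtimes D$ with $D=(\Z/p^2)^\times$. The places above $x|_{F_1}$ form the $D$-set $(\Z/p^2)^3$. The primitive vectors give $r(E)\ge p^4\ge2|D|+10$.
\end{proof}

\begin{lemma}\label{grow}
Let $E$ be a large stage and $t=r(E)-m-2$. Let $V$ be the kernel of $E^-/p\to E_w^\times/p$. Put $E_1=E(V^{1/p})$ and $B=\Gal(E_1/E)$. Then $E_1$ is a stage with the same completion and the same group $D$. The places above $w$ form the $D$-set $B$, and each $d\ne1$ in $D$ fixes a subspace of $B$ of codimension at least $t$. Moreover $r(E_1)>r(E)$.
\end{lemma}

\begin{proof}
The field $E_1$ is Galois over $E^D$, and $w$ splits completely in it. So $\Gal(E_1/E^D)=B\rtimes D$, where $D$ is the decomposition group of $x$. This gives the statements about the completion and the places. As $E^-/p$ injects into $E^\times/p$, we have $B=\Hom(V,\mu_p)$.

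Put $r=r(E)$ and let $\mathcal E$ be $E^-$ modulo torsion. Then $\mathcal E\otimes\Q\supset\Q[D]^r$. Let $d\in D$ have prime order, and let it act on $\mu_p$ by $\omega\in\F_p^\times$. We claim that $d-\omega$ has rank at least $r$ on $\mathcal E/p$. If the order is not $p$, this is clear from the eigenvalues. If the order is $p$, then $\omega=1$. The kernel of $1+d+\dots+d^{p-1}$ on $\mathcal E\otimes\Z_p$ is then saturated, and is free of rank at least $r$ over $\Z_p[\mu_p]$. So the rank is at least $(p-2)r$.

Since $\dim E_w^\times/p=m+2$, the rank of $d-\omega$ on $V$ is at least $t$. This rank is the codimension of the fixed space of $d$ in $B$. As $p^t\ge2m$, at least half the points of $B$ have trivial stabiliser. They remain free for $D\times\langle c\rangle$, because $cw\ne w$. Finally $t\ge r/2+3$ and $2m<r$, so $r(E_1)\ge p^t/2m>r$.
\end{proof}

\begin{lemma}\label{enlarge}
If there is a large stage with completion $M$, there is one whose completion contains the $p$th roots of all elements of $M$.
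\end{lemma}

\begin{proof}
By Lemma \ref{grow} we may assume that $t$ is as large as we wish, with $m$ fixed. Form $E_1$ as in that lemma, and let $w_1=x|_{E_1}$. Choose $b\in B$ with trivial stabiliser in $D$, and put $w_2=bw_1$. Let $B_0$ be the $D$-submodule generated by $b$, and $\Delta=B_0\rtimes D$. Then $|\Delta|\le mp^m$. Each $d\ne1$ fixes a subspace of codimension at least $t-m$ in $B/B_0$. So for large $t$ the group $\Delta$ has at least $|\Delta|^2$ free orbits on the places above $w$. Let $z_1,z_2,\dots$ represent them.

Let $\tau\in\Sigma_{E_1}$ induce $w_1$, and let $\lambda\in\Q[\tau\Delta]$ have a non-zero coefficient at $\rho$. Choose $g_i\in G_\Q$ with $[g_i\rho]=z_i$. By (\ref{val}), the valuation of $(g_i\lambda)(\pi_{z_j}/c\pi_{z_j})$ is non-zero exactly when $i=j$. By Lemma \ref{slope}(ii), the logarithms of the $\pi_{z_j}/c\pi_{z_j}$ span $\prod_{y\in\Delta w_1}E_{1,y}$. These elements are units at the places of $\Delta w_1$, and the $\pi_y/c\pi_y$ supply the valuations. Hence
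$$E_1^-\otimes\Z_p\longrightarrow\widehat E_{1,w_1}^\times\times\prod_{y\in Dw_2}\widehat E_{1,y}^\times$$
has open image. Let $U_0$ be its kernel, and $U$ the kernel of the map to the second factor. Then $U$ is $D$-stable and has open image in $\widehat M^\times$.

Let $N_a=E_1(\mu_{p^a},U^{1/p^a})$. It is Galois over $E_1^D$, so it is a stage. Its group $D_a$ has order at most $mp^{a(m+3)}$. For large $a$ its completion contains the $p$th roots of all elements of $M$. It remains to count free orbits.

Put $s=2m+7$. The quotient of $E_1^-\otimes\Z_p$ by $U_0$ has at most $(m+1)(m+2)$ generators, and the rank of $E_1^-$ is large. So there are $u_1,\dots,u_s\in U_0$ that are independent modulo $p$th powers and roots of unity. Let $N_a^0$ be obtained from $E_1(\mu_{p^a})$ by adjoining their $p^a$th roots. Its group over $E_1(\mu_{p^a})$ is $(\Z/p^a)^s$.

Fix a place $z$ of $E_1(\mu_{p^a})$ above $w_2$. It splits completely in $N_a$. Suppose a place of $N_a$ above $z$ is fixed by some $d\neq1$ in $D_a$. Then $d$ is trivial on $E_1$, by the choice of $w_2$, and is non-trivial on $\mu_{p^a}$. Replacing $d$ by a power, we may assume that it acts on $\mu_{p^a}$ by $1+p^{a-1}$. This determines the restriction $\bar d$ of $d$ to $N_a^0$, since the $u_i$ are trivial at $w_1$. The places of $N_a^0$ above $z$ that are fixed by $\bar d$, if there are any, form a torsor under $p(\Z/p^a)^s$.

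So at least $p^{as}/2$ places of $N_a$ above $w$ have trivial stabiliser in $D_a$. Thus $r(N_a)\ge p^{a(m+4)}/2m$, which exceeds $2|D_a|+10$ for large $a$.
\end{proof}

The three lemmas together give the following.

\begin{prop}\label{tower}
Let $M_0$ be a finite extension of $\Q_p$ inside the maximal pro-$p$ extension of $K_x(\mu_p)$. There are stages $E_1\subsetneq E_2\subsetneq\cdots$, all with the same completion $M\supset M_0$, such that $r(E_i)\to\infty$.
\end{prop}

By Corollary \ref{closed}(i), the map $\deg$ is defined on $D_x$ and on $D_{x'}$.

\begin{cor}\label{degree}
We have $\deg\sigma(g)=\deg g$ for all $g\in D_x$.
\end{cor}

\begin{proof}
Let $n$ be large. By Zsigmondy's theorem there is a prime $\ell$ modulo which $p$ has order $p^n$. It is prime to $[K:\Q]!$ and is unramified in $F$. Choose a stage $E$ whose residue field $k_w$ contains $\mu_\ell$, and a character $\eta$ of $k_w^\times$ of order $\ell$. For a unit $u$ of $E$, the quotient $u/c(u)$ is a root of unity of order prime to $\ell$. So $a\mapsto\eta(a/c(a))$ extends to a character of the ray class group of modulus $w\cdot cw$. Hence $\ell$ divides the ramification index of $\tK_x/K_x$.

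Thus $D_x$ has a finite quotient $Q$ with a normal subgroup $J$ of order $\ell$, on which $g$ acts by $p^{\deg g}$. For large $n$ this action is non-trivial, so $J\subset[Q,Q]$. Now view $Q$ as a quotient of $D_{x'}$. Then $J$ lies in the inertia group and injects into its tame quotient. So $g$ also acts on $J$ by $p^{\deg\sigma(g)}$. Therefore the two degrees agree modulo $p^n$.
\end{proof}

\section{Hecke characters}

Let $L/K$ be finite in $\tK$ and $y\in P_L$. By Corollary \ref{closed}(i) and Proposition \ref{local}, $\sigma$ induces an isomorphism
$$\sigma_y:\Hom(L_y^\times,\aQp)\to\Hom(L'^{\,\times}_{y'},\aQp).$$
It takes $\deg_y$ to $\deg_{y'}$. So the $\sigma_y$ induce an isomorphism $\theta:\aQp[\Sigma_L]\to\aQp[\Sigma_{L'}]$ on weights.

\begin{prop}\label{rational}
If $L\subset\Omega_K$, then $\theta$ maps $\Q[\Sigma_L]$ onto $\Q[\Sigma_{L'}]$, and $\sigma_y(\log\lambda_y)=\log(\theta\lambda)_{y'}$ for all $\lambda$ and $y$.
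\end{prop}

\begin{proof}
Let $R_y$ be the $\Q$-span of the functions $\log\tau$ on $L_y^\times$. Since local degrees agree, it is enough to show that $\sigma_y(R_y)\subset R_{y'}$. Choose $x$ above $y$, and stages $E_i$ as in Proposition \ref{tower} with $M\supset L_y$. Put $L_i=KE_i$. All places above $p$ split completely in $L_i/E_i$, so $L_{i,x}=M$. A homomorphism lies in $R_y$ if and only if its composite with the norm from a finite extension lies in the corresponding space for that extension. So it is enough to treat the place $x$ of one of the $L_i$.

We may assume that $[L_i:E_i]$ is constant. Let $T_i$ be the set of places of $L_i$ above $x|_{E_i}$ or its complex conjugate. Restriction $T_{i+1}\to T_i$ is bijective and preserves local degrees, and the same holds for $T_{i+1}'\to T_i'$. Put $L_\infty=\bigcup L_i$. There is then a finite set $S\subset\Sigma_{L_\infty}$ that restricts bijectively, for each $i$, onto the embeddings of $L_i$ inducing a place of $T_i$. Let $Y\subset L_\infty^\times\otimes\Q$ be spanned by the $p$-units of the $L_i$ that are units at $T_i$. Define $S'$ and $Y'$ in the same way.

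Call $\lambda\in\Q[S]$ \emph{small} if $\lambda(Y)$ has finite dimension. Call it \emph{balanced} if $(1+c)g\lambda=0$ for all $g\in G_\Q$. We use the same words on the primed side. Note that $G_\Q$ acts transitively on the infinite set $\Sigma_{L_\infty}$. So the $g$ that move one given finite subset off another form a dense open set. The same holds for $\Sigma_{L'_\infty}$.

\smallskip
\emph{Step 1. A small $\lambda\in\Q[S]$ is zero.} Suppose that $\lambda_\rho\ne0$. For each of the $r(E_i)$ free orbits on $P_{E_i}$, choose $g_j$ such that $y_j=[g_j\rho]\in P_{L_i}$ lies above that orbit. The elements of $g_jS$ induce distinct places of $L_i$, all above that orbit. By (\ref{val}), the valuation of $(g_j\lambda)(\pi_{y_k})$ is non-zero exactly when $j=k$. So $\dim\lambda(Y)\ge r(E_i)$ for all $i$.

\smallskip
\emph{Step 2. Let $\kappa\in\aQp[S]$ satisfy $\log\kappa(Y)\subset\cL$. Then $\kappa$ is the sum of an element of $\Q[S]$ and a $\aQp$-linear combination of small elements. The same holds for $S'$.} Pair $\Lambda=\Q[S]\oplus\Q$ with $Y$ by
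$$\big((\lambda,a),u\big)\mapsto\log\lambda(u)+a\log\kappa(u).$$
Let $\Lambda_0$ be the subspace of elements whose values span a finite-dimensional $\Q$-space. Then $\Lambda_0^\perp$ has finite codimension. By Lemma \ref{slope}(ii), the pairing on $\Lambda/\Lambda_0\times\Lambda_0^\perp$ has rank $\dim\Lambda/\Lambda_0$. The vector $(\kappa,-1)$ is orthogonal to $Y$, so it lies in $\Lambda_0\otimes\aQp$. Hence $\Lambda_0$ contains some $(\lambda,-1)$, and $\kappa-\lambda\in(\Lambda_0\cap\Q[S])\otimes\aQp$.

\smallskip
\emph{Step 3. If $\lambda\in\Q[S]$ is balanced, then $\log(\theta\lambda)(Y')=\log\lambda(Y)$. The same holds with the two sides exchanged.} By Lemma \ref{dirichlet}, $\lambda$ is the weight of a character $\psi_i$ of $\Pi_{L_i}$. The character $\psi_i\circ\sigma^{-1}$ has weight $\theta\lambda\in\aQp[S']$, which does not depend on $i$. At $y\notin T_i$ the local component of $\psi_i$ is $e_y\deg_y$, so that of $\psi_i\circ\sigma^{-1}$ is $e_y\deg_{y'}$. By (\ref{rec}), both spaces in question are spanned by these $e_y$, as $i$ and $y$ vary.

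\smallskip
\emph{Step 4. A small $\lambda'\in\Q[S']$ is zero.} Let $V\subset\Q[\Sigma_{L'_\infty}]$ be the span of $G_\Q\lambda'$. Lemma \ref{dirichlet}, applied to each $L_i'$, shows that $(1+c)V$ has finite dimension. So it is supported on a finite $c$-stable set $\Xi$. If $gS'$ does not meet $\Xi$, then $(1+c)g\lambda'=0$. Such $g$ are dense, and the restriction of $(1+c)g\lambda'$ to each $L_i'$ is locally constant in $g$. Hence $\lambda'$ is balanced. By Step 3, $\log(\theta^{-1}\lambda')(Y)$ is a finite-dimensional subspace of $\cL$. By Steps 1 and 2, $\theta^{-1}\lambda'$ is rational. It is then small, and so it is zero.

\smallskip
\emph{Step 5. Conclusion.} Let $\tau$ be an embedding of $\bigcup E_i$ that induces $x$. Let $\lambda\in\Q[S]$ be the sum of the extensions of $\tau$ to $L_\infty$, minus the sum of the extensions of $c\tau$. It is balanced, because the $E_i$ are CM fields. By Steps 2, 3 and 4, $\lambda'=\theta\lambda$ is rational. It kills the units of every $L'_i$ and has finite support, so it is balanced by Lemma \ref{dirichlet}.

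For $y\notin T_i$ the elements $\lambda(\pi_y)$ and $\lambda'(\pi_{y'})$ have the same logarithm $-e_y$, and both have valuation $0$. So they are equal. By (\ref{val}), $[g\lambda]$ and $[g\lambda']$ agree on $P_{L_i}\smallsetminus T_i$ for every $g\in G_\Q$.

Suppose that $gS\cap S$ and $gS'\cap S'$ are empty. Then $[g\lambda]$ and $[g\lambda']$ both vanish on $T_i$ for large $i$. So they agree on all of $P_{L_i}$ for large $i$, and hence for every $i$. By density, they agree on $P_{L_i}$ for every $g$.

Now let $y\in T_i$. By (\ref{val}) the $p$-unit $\lambda(\pi_y)/\lambda'(\pi_{y'})$ is a unit. All its conjugates have absolute value $1$, as $\lambda$ and $\lambda'$ are balanced. So it is trivial. This says that $\psi_i$ and $\psi_i\circ\sigma^{-1}$ have the same coefficient $e_y$. Therefore $\sigma_y(\log\lambda_y)=\log\lambda'_{y'}\in R_{y'}$. For $y=x|_{L_i}$, the element $\lambda_y$ is a single embedding, and every embedding that induces $y$ arises from some $\tau$.
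\end{proof}

\section{Comparing unit groups}

\begin{prop}\label{overlap}
Let $L_0\subset\Omega_K$ be a totally imaginary finite extension of $K$. Let $\eta$ be a complex character of $\Pi_{L_0}$ of $p$-power order, and $L/L_0$ the extension it cuts out. Suppose that some place above $p$ splits completely in $L/L_0$, and that $L\not\subset L_0\Q^{\cm}$. Put $\eta'=\eta\circ\sigma^{-1}$. Then for some $a,b$ prime to $p$, the representations $\Ind_{L_0}^\Q\eta^a$ and $\Ind_{L_0'}^\Q\eta'^{\,b}$ of $G_\Q$ have a common constituent.
\end{prop}

\begin{proof}
Note that $L\subset\Omega_K$. Identify the non-trivial cyclic group $\Gamma=\Gal(L/L_0)$ with $\Gal(L'/L'_0)$. The map $\theta$ is $\Gamma$-equivariant. For a $\Gamma$-module $A$, let $A^*$ be the summand of $A\otimes\Q$ that belongs to the faithful characters of $\Gamma$. Put
$$\Lambda=\Q[\Sigma_L]^*,\qquad d=\dim\Lambda,\qquad U=(O_L^\times)^*,\qquad U'=(O_{L'}^\times)^*.$$
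As $L_0$ is totally imaginary, $\dim U=d/2$. As a representation of $G_\Q$, $\Lambda\otimes\C$ is the sum of the $\Ind\,\eta^a$, and $\theta\Lambda\otimes\C$ is the sum of the $\Ind\,\eta'^{\,b}$. Neither contains the trivial representation. Assume that they have no common constituent.

Let $Y$ be the space of pairs $(u,u')$ in $(O_L[1/p]^\times)^*\times(O_{L'}[1/p]^\times)^*$ such that $\deg_yu=\deg_{y'}u'$ for all $y$. It contains $U\times U'$. The inclusion is strict, since some place above $p$ splits completely. By Proposition \ref{rational} the pairing
$$\big(\lambda,(u,u')\big)\mapsto\log\lambda(u)-\log(\theta\lambda)(u')$$
on $\Lambda\times Y$ takes values in $\cL$. We record three properties.

First, let $\kappa\in\Lambda\otimes\aQp$ be orthogonal to $U$ or to $U'$. Then $\kappa$ and $\theta\kappa$ are the weights of two characters that correspond under $\sigma$. By Proposition \ref{rational} these have the same coefficients $e_y$. By (\ref{rec}), $\kappa$ is orthogonal to $Y$. So for each $\Lambda_1\subset\Lambda$, the rank $\rk(\Lambda_1)$ may be computed on $U$ alone, or on $U'$ alone. In particular
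\begin{equation}\label{upper}
\rk(\Lambda)\le d/2 .
\end{equation}

Second, the $G_\Q$-modules generated by $\lambda(u)$, by $(\theta\lambda)(u')$ and by $p$ have pairwise no common constituent. So $\lambda$ is orthogonal to $(u,u')$ only if $\lambda(u)=(\theta\lambda)(u')=1$. In particular $\Lambda^\perp=0$. Together with the first property, this gives
\begin{equation}\label{double}
\nu(\Lambda_1)\ge2\rk(\Lambda_1)\ \text{ for all }\Lambda_1,\qquad\nu(\Lambda)=\dim Y>2\rk(\Lambda).
\end{equation}

Third, no $\lambda\ne0$ in $\Lambda$ is orthogonal to $U$. Otherwise Lemma \ref{dirichlet} shows that $c$ acts as $-1$ on the span of $G_\Q\lambda$. A constituent of some $\Ind\,\eta^a$ then factors through $\Gal(\Q^{\cm}/\Q)$. Its restriction to $G_{L_0}$ contains $\eta^a$, which contradicts $L\not\subset L_0\Q^{\cm}$.

Now choose $\Lambda_1\ne0$ for which $\mu=\nu(\Lambda_1)/\dim\Lambda_1$ is minimal. By the third property $\mu>0$. Lemma \ref{slope}(i) for $\Lambda_1$, and (\ref{double}), give $\mu\ge2\mu/(1+\mu)$. So $\mu\ge1$. The lemma for $\Lambda$ gives $\rk(\Lambda)\ge d/2$, and then $\nu(\Lambda)>d$ by (\ref{double}). The strict form of the lemma now gives $\rk(\Lambda)>d/2$. This contradicts (\ref{upper}).
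\end{proof}

\section{Proof of Theorems \ref{main} and \ref{isom}}

It is enough to prove Theorem \ref{isom}. Let $L\subset\Omega_K$ be finite and Galois over $K$. Let $n=[L:\Q]$, and let $m$ be the largest local degree of $L$ at $p$. Call $L$ \emph{big} if $n\ge100(m+1)$, and $L$ contains some $H_j$ such that $c$ is not central in $\Gal(H_j/\Q)$. For any $L$ the field $LH_j$ is big when $j$ is large. So $\Omega_K$ is the union of the big fields. We fix one.

\subsection{Characters determine the field}

The group $G_\Q$ acts by conjugation on $\varinjlim_N\Hom(G_N,\Q_p)$, where $N$ runs over the number fields. The space of invariants of $G_N$ is $Z(N)=\Hom(\Pi_N,\Q_p)$. We have $\dim Z(N)>r_2(N)$, where $r_2$ is the number of complex places. In particular $\dim Z(L)>n/2$. By Theorem \ref{WM}(ii),
\begin{equation}\label{sub}
\dim Z(N)\le\tfrac34[N:\Q]+\tfrac12<0.4\,n\qquad\text{if }[N:\Q]\le n/2 .
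\end{equation}

\begin{lemma}\label{scalar}
Suppose that $g\in G_\Q$ acts as a scalar on a subspace $Z_1\subset Z(L)$ of codimension at most $2(m+1)$. Then $g$ is trivial on $L$.
\end{lemma}

\begin{proof}
We have $\dim Z_1\ge0.48\,n$ and $Z_1\subset Z(L\cap gL)$. So $gL=L$ by (\ref{sub}). By (\ref{sub}) again, the order $o$ of $g$ on $L$ is equal to the order of the scalar. The eigenspaces of $g$ on the space $\aQp[\Sigma_L]$ of weights have dimension $n/o$. Hence $o\le2$.

Suppose that $o=2$, and let $L_1\subset L$ be the fixed field. The field $L_1\cap H_j$ has index at most $2$ in $H_j$, and $c$ is not central. So at most half of its embeddings are real, and the same holds for $L_1$. Thus $\dim Z(L_1)>n/8>2(m+1)$, and $Z(L_1)$ meets $Z_1$ non-trivially. This is impossible, as $g$ acts on $Z_1$ by $-1$.
\end{proof}

\subsection{The isomorphism}

Write $\sigma_*\psi=\psi\circ\sigma^{-1}\in Z(L')$ for $\psi\in Z(L)$. For $y\in P_L$ let $Z_y\subset Z(L)$ consist of the characters with $\psi_y=0$. It has codimension at most $m+1$, so $\dim Z_y\ge0.49\,n$. Let $Z^{\cm}$ consist of the characters that vanish on $G_{L\Q^{\cm}}$. These come from the maximal totally real subfield of $L$. As $L$ contains $\mu_p$ and is not a CM field, $\dim Z^{\cm}\le n/4$.

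Let $N$ be a finite Galois extension of $\Q$ containing $L$ and $L'$. Take $\psi\in Z_y\smallsetminus Z^{\cm}$, scaled to have image $\Z_p$. For large $s$, Proposition \ref{overlap} applies to the character $\psi\bmod p^s$. Restrict the common constituent to $G_N$. We get $g_s\in\Gal(N/\Q)$ and $a_s\in\Z_p^\times$ such that $\sigma_*\psi\equiv a_s\,g_s\psi\pmod{p^s}$ on $G_N$. By compactness,
\begin{equation}\label{prop}
\sigma_*\psi=a\,g\psi
\end{equation}
for some $g\in\Gal(N/\Q)$ and $a\in\Z_p^\times$.

For fixed $(a,g)$ the solutions of (\ref{prop}) form a subspace of $Z_y$. For fixed $g$, non-zero solutions with distinct values of $a$ are linearly independent. So $Z_y$ is covered by finitely many of these subspaces and the proper subspace $Z_y\cap Z^{\cm}$. Hence one pair $(a_y,g_y)$ satisfies (\ref{prop}) on all of $Z_y$.

The space $\sigma_*Z_y=g_yZ_y$ lies in $Z(L'\cap g_yL)$, and $[L':\Q]=n$. So $g_yL=L'$ by (\ref{sub}). For any $y,z\in P_L$, the element $g_z^{-1}g_y$ acts as a scalar on $Z_y\cap Z_z$. By Lemma \ref{scalar}, the isomorphism $g_L=g_y|_L:L\to L'$ depends neither on $y$ nor on the choice of $(a_y,g_y)$. For $\gamma\in\Pi_K$, the element $\sigma(\gamma)g_y\gamma^{-1}$ satisfies (\ref{prop}) on $Z_{\gamma y}$. Therefore
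$$\sigma(\gamma)g_L=g_L\gamma\quad\text{on }L .$$

For each big $L$, the isomorphisms $L\to L'$ with this property form a non-empty finite set. These sets form an inverse system under restriction. An element of the limit is an embedding $g$ of $\Omega_K$ with $\sigma(\gamma)g=g\gamma$. Taking invariants gives $g(K)=K'$, and hence $g(\Omega_K)=\Omega_{K'}$.

Two such isomorphisms differ by an automorphism of $\Omega_K$ that commutes with $\Gal(\Omega_K/K)$. This automorphism preserves each big $L$. It acts trivially on $Z(L)$, whose elements factor through $\Gal(\Omega_K/L)$. By Lemma \ref{scalar} it is the identity. This completes the proof.

\section{Corollaries}\label{cors}

\subsection{Proof of Corollary \ref{cofinal}}

Let $K_0$ be a number field. Choose a finite Galois extension $M/\Q_p$, of degree $m$, that contains $\mu_p$ and all completions of $K_0$ at $p$. By Hilbert's irreducibility theorem with weak approximation, for each $s$ there is a totally real field of degree $sm$ with $p$-adic algebra $M^s$, whose normal closure $F_0$ has group $S_{sm}$. Let $k$ be an imaginary quadratic field in which $p$ splits, and put $F=F_0k(\mu_p)$.

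This is a Galois CM field whose completions at $p$ are all $M$. A decomposition group $D$ acts trivially on $k$, so it does not contain $c$, and it injects into $S_{sm}$. The proportion of the places of $F_0$ above $p$ that are fixed by a given $d\ne1$ is at most $m$ divided by the size of the conjugacy class of $d$. This tends to $0$ as $s$ grows. So (b) holds for large $s$, and $K=K_0F$ is admissible.

\subsection{Proof of Corollary \ref{quadratic}}

Suppose first that $K_1/K$ is a finite Galois extension in $\tK$, and that $K_1$ is admissible. We claim that $K$ is determined by $\Pi_K$. Given $\sigma$, apply Theorem \ref{isom} to its restriction to $\Pi_{K_1}$, to get $g$. For $\gamma\in\Pi_K$, the isomorphism $\sigma(\gamma)g\gamma^{-1}$ has the property that defines $g$. So it is equal to $g$, and hence $g(K)=K'$.

Now let $K$ be quadratic, with $p$ split. Suppose that its discriminant has at least four odd prime factors, and that one of them, $\ell$, satisfies $\ell\equiv3\pmod4$ and $\big(\frac{-\ell}{p}\big)=1$. This holds for a set of discriminants of density one, because the sum of $1/\ell$ over such primes diverges. The narrow genus field of $K$ is multiquadratic of degree at least $16$, and is unramified over $K$ at all finite places. Let $K_1$ be the decomposition field of $p$ in it. Then $K_1$ contains $K$ and $\sqrt{-\ell}$, and has degree at least $8$. So it is a CM field satisfying (a).

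\subsection{Proof of Corollary \ref{finite}}

By Hermite's theorem, $\Pi_K$ has only finitely many open subgroups of each index. A profinite group with this property is isomorphic to any profinite group that has the same finite quotients (\cite{FJ}, Proposition 16.10.7). Now apply Theorem \ref{isom}.

\section{Some remarks}\label{remarks}

Admissibility enters through Proposition \ref{tower}. The method needs a CM field with enough split places above $p$, whose completions contain those of $K$. For $K=\Q$ and general $p$ we do not know how to find such a field inside $\widetilde\Q$. So the group $\Pi_\Q$ of \cite{Kh} is covered by Proposition \ref{local}, but we do not show that all its automorphisms are inner.

The restriction to $\Omega_K$ has the same source. Kummer theory enlarges the completions of our CM fields only by $p$-extensions. When a second prime may ramify, Chenevier and Clozel \cite{CC} realise every local extension by means of automorphic forms, but their fields need not be CM fields.

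A proof of the algebraic independence of $p$-adic logarithms of algebraic numbers has very recently been announced, see the account in \cite{ATG}. We have not used it. Our only input from transcendence theory is Theorem \ref{WM}.

\end{document}
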